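\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\s}{\mathfrak{S}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\hgt}{\mathrm{ht}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{A hook formula for the Newton strata of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Shimura variety of Hodge type with good reduction at $p$, we compare the cycle classes of the closed Newton strata with the Schubert classes of the compact dual. If the group splits at $p$, each stratum represents a multiple of a single Schubert class. The multiple is a product of factors $p^h-1$ over hook lengths $h$, times a power of $p$, and this power is $1$ except possibly in one family of type $\mathrm D$. At an arbitrary good prime, only the Schubert classes in one weight space occur. The proof is by torus localization and is uniform in the root system.
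\end{abstract}

\maketitle

\section{Introduction}

Deuring's mass formula says that the supersingular points of a modular curve in characteristic $p$ represent $p-1$ times the class of the Hodge bundle. On a general Shimura variety, the division into ordinary and supersingular points extends in two ways, to the Ekedahl--Oort stratification and to the Newton stratification. One would like to extend Deuring's formula to both.

For Ekedahl--Oort strata this was done by van der Geer and Ekedahl \cite{vdG,EvdG} in the Siegel case, and by Wedhorn and Ziegler \cite{WZ} for all Shimura varieties of Hodge type. These strata come from degeneracy loci for two flags in the de Rham bundle.

The Newton point cannot be read from the de Rham bundle modulo $p$, and much less is known about it. Wedhorn and Ziegler announced that the classes of Newton strata are tautological, without giving a formula. Van der Geer and Harashita \cite{GH} studied the supersingular locus of the Siegel variety, and noted that the classes of Newton strata are not known in general. Outside the Siegel case, the formulas we know of in the literature concern strata which are unions of Ekedahl--Oort strata.

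In this paper we treat all Newton strata and all root systems together. The case of unitary groups of arbitrary signature is included.

\subsection{Schubert classes}
Let $\Sh$ be the geometric special fibre of a Shimura variety of Hodge type, with hyperspecial level at $p>2$ and neat level away from $p$. Let $G$ be the adjoint group of its reductive model over $\Z_p$. Fix a Borel pair $T\subset B$, with Weyl group $W$, simple roots $\alpha_1,\dots,\alpha_r$ and fundamental weights $\omega_1,\dots,\omega_r$. We write $\sigma$ for Frobenius. Let $\mu$ be the Hodge cocharacter, which is minuscule; we take it {\em antidominant}.

The Schubert classes of the compact dual are indexed by $\lambda\in W\mu$. The codimension $|\lambda|$ is the cardinality of
$$\Inv(\lambda)=\{\alpha>0 : \langle\alpha,\lambda\rangle=1\}.$$
The heights $\hgt(\alpha^\vee)$, for $\alpha\in\Inv(\lambda)$, are the {\em hook lengths} of $\lambda$.

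A Schubert class is a characteristic class of homogeneous bundles. The same expression in automorphic bundles gives a class $\s_\lambda$ in the Chow ring $\CH^*(\Sh)$. Signs are chosen so that Hasse invariants have positive weight. All Chow rings have rational coefficients.

\subsection{Newton strata}
The Newton point $\nu_x$ of $x\in\Sh$ is a rational cocharacter, again taken antidominant. For a $\sigma$-orbit $o$ of simple roots put $\omega_o=\sum_{i\in o}\omega_i$. For a rational cocharacter $\nu$ put
$$s_o(\nu)=\langle\omega_o,\nu-\mu\rangle,\qquad n_o(\nu)=\lceil s_o(\nu)\rceil,\qquad d(\nu)=\sum_o n_o(\nu).$$
If $\nu$ is a Newton point, the {\em closed Newton stratum} is the reduced subscheme
$$\Sh_\nu=\{x : s_o(\nu_x)\ge s_o(\nu)\text{ for all }o\}.$$
It has pure codimension $d(\nu)$ by a theorem of Hamacher \cite{Ha}.

\subsection{The hook formula}
If $G$ is split, each orbit is a single simple root, and we put
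$$\lambda_\nu=\mu+\sum_i n_i(\nu)\,\alpha_i^\vee .$$
This is the best integral approximation of $\nu$ in the sense of Hamacher and Viehmann, and it lies in $W\mu$ \cite{HV}.

\begin{thm}[Hook formula]\label{thm:hook}
If $G$ is split, then for every Newton point $\nu$ there is an integer $e\ge0$ such that
\begin{equation}\label{eq:hook}
[\Sh_\nu]=p^{e}\prod_{\alpha\in\Inv(\lambda_\nu)}\bigl(p^{\hgt(\alpha^\vee)}-1\bigr)\cdot\s_{\lambda_\nu}.
\end{equation}
We have $e=0$ provided that $G$ has no simple factor of type $\mathrm D_n$, $n\ge5$, on which $\mu$ is a half-spin coweight.
\end{thm}

For example, take a unitary group of signature $(a,b)$ for an imaginary quadratic field in which $p$ splits. The lattice points lying on or above the Hodge polygon and strictly below the Newton polygon form a Young diagram $\lambda$ in an $a\times b$ rectangle. The theorem reads
$$[\Sh_\nu]=\prod_{\square\in\lambda}\bigl(p^{h(\square)}-1\bigr)\cdot s_\lambda(\mathbb E),$$
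where $h(\square)$ is the usual hook length, $s_\lambda$ is the Schur polynomial, and $\mathbb E$ is the summand of rank $a$ of the Hodge bundle.

\subsection{Arbitrary good primes}
If $G$ is not split, several weights may have the same numbers $n_o$. They span the weight space which appears in the Chen--Zhu conjecture on affine Deligne--Lusztig varieties (see \cite{HV}).

\begin{thm}\label{thm:weight}
For every $G$ and every Newton point $\nu$, the class $[\Sh_\nu]$ is a linear combination of those $\s_\lambda$ for which $n_o(\lambda)=n_o(\nu)$ for all $o$.
\end{thm}

For instance, take signature $(a,b)$ with $ab$ even and $p$ inert. Then the class of the supersingular locus involves only the self-complementary partitions in the $a\times b$ rectangle. For basic loci of middle dimension, the same weight space occurs in the work of Xiao and Zhu \cite{XZ} on Tate classes.

We do not determine the coefficients in Theorem \ref{thm:weight} for non-split $G$, nor the exponent $e$ in the half-spin case. We also do not treat compactifications of $\Sh$.

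\subsection{Localization}
The method comes from the work of Ikeda, Mihalcea and Naruse \cite{IMN} on double Schubert polynomials. They recognize an element of a ring as a Schubert class from its values at torus-fixed points, and they compute with the left action of the Weyl group on these values. Rim\'anyi's restriction equations \cite{Ri} are in the same spirit.

The space which classifies Newton strata has no torus-fixed points. We create some by letting the Frobenius matrix degenerate in the wonderful compactification of $G$. Newton slopes still make sense on the boundary. At one family of fixed points they give the vanishing conditions of a Schubert class. A second family, attached to Coxeter elements, gives the constant.

\subsection{Comparison with known formulas}
For the Siegel variety and a one-row partition, (\ref{eq:hook}) is van der Geer's formula for the $p$-rank loci \cite{vdG}.

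For the supersingular locus in genus $g$, the strict partition is $(g,g-2,\dots)$. The universal class of Theorem \ref{thm:univ} then agrees with the formulas of \cite{GH} for $g\le3$. For $g=4$ it has an additional factor $p+1$. For $g\ge5$ it is a multiple of a Schur $Q$-function, whereas \cite{GH} gives a monomial in the Chern classes. The statements of \cite{GH} concern a toroidal compactification, and both expressions vanish on the open variety. One would nevertheless expect them to agree, and we have not located the source of the discrepancy. Nothing below depends on \cite{GH}.

\subsection{Organization}
Section \ref{sec:schubert} recalls equivariant Schubert classes and minuscule posets. In section \ref{sec:displays} we reduce both theorems to a statement about $G$ alone, which also covers the types $\mathrm E_6$ and $\mathrm E_7$. In section \ref{sec:loc} we define the localization maps and prove Theorem \ref{thm:weight}. Section \ref{sec:coxeter} derives and solves a recursion for the localizations at Coxeter elements. Its initial value is computed in section \ref{sec:normal}, where Theorem \ref{thm:hook} is proved. Section \ref{sec:table} contains a table.

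\section{Equivariant Schubert classes}\label{sec:schubert}

\subsection{Equivariant Chow rings}\label{ssec:chow}
We work over $k=\overline{\mathbb F}_p$ and refer to \cite{EG,Bri}. Let $S=\CH^*_T(pt)$ be the symmetric algebra on the rational characters of $T$.

Pull-back along a fibration in affine spaces is an isomorphism. Restriction to a subtorus is the quotient by the characters which are trivial on it. If $f:X'\to X$ is an equivariant morphism of smooth varieties and $Z$ is an invariant cycle on $X$, then $f^*[Z]$ is supported on $f^{-1}(Z)$. Two consequences will be used.
\begin{enumerate}
\item The localization of $[Z]$ at a fixed point outside $Z$ is zero.
\item Suppose that $X'$ is a representation and $f^{-1}(Z)$ lies in a subrepresentation $X''$. Then the localization of $[Z]$ at $f(0)$ is divisible by the product of the weights of $X'/X''$.
\end{enumerate}

\subsection{Schubert classes and the left action}
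The ring $\CH^*_{T\times T}(G)=\CH^*_T(G/B)$ embeds by localization in the ring of functions $W\to S$. A character of the first torus becomes a constant function, and a character $\chi$ of the second becomes $v\mapsto v\chi$. Killing the characters of the first torus gives the coinvariant algebra $C=S/(S^W_+)$ of the second.

The classes $\eta$ for which $\eta(v)$ depends only on $v\mu$ are regarded as functions on $W\mu$. A simple reflection acts on them by $(s_i^L\eta)(\lambda)=s_i(\eta(s_i\lambda))$. Write $\lambda=\mu+\sum_i n_i(\lambda)\alpha_i^\vee$. Then $|\lambda|=\sum_i n_i(\lambda)$, and the Bruhat order $\lambda\le\lambda'$ means that $n_i(\lambda)\le n_i(\lambda')$ for all $i$.

\begin{prop}[see {\cite[\S2]{IMN}, \cite{Kn}}]\label{prop:schubert}
These classes have an $S$-basis $\s_\lambda$, $\lambda\in W\mu$, with $\deg\s_\lambda=|\lambda|$, such that:
\begin{enumerate}
\item $\s_\lambda(\lambda')=0$ unless $\lambda\le\lambda'$, and $\s_\lambda(\lambda)=\prod_{\alpha\in\Inv(\lambda)}\alpha$;
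\item $\s_\lambda(\lambda')\equiv\s_\lambda(s_\alpha\lambda')$ modulo $\alpha$, for every root $\alpha$;
\item $s_i^L\s_\lambda=\s_\lambda-\alpha_i\,\s_{\lambda-\alpha_i^\vee}$, where the last term is omitted if $\lambda-\alpha_i^\vee\notin W\mu$.
\end{enumerate}
The Schubert classes are also a basis over $\Z$.
\end{prop}

We denote the image of $\s_\lambda$ in $C$ by $\overline\s_\lambda$. In degree one it is $-\omega_i$, where $\lambda=\mu+\alpha_i^\vee$.

\subsection{Minuscule posets}\label{ssec:heap}
Let $G$ be simple and split, and let $\mu\ne0$. Number the Dynkin diagram so that $\langle\alpha_1,\mu\rangle=-1$ and the numbers increase along paths leading away from the node $1$. The nodes other than $j$ on the path from $1$ to $j$ are the {\em ancestors} of $j$.

We recall some facts from \cite{Pr,Ste}. The weights $\lambda\in W\mu$ correspond to the order ideals $P_\lambda$ of a finite poset whose elements are coloured by $1,\dots,r$. Adding an element of colour $i$ to $P_\lambda$ adds $\alpha_i^\vee$ to $\lambda$. The poset is ranked and has a least element, of colour $1$. Elements of equal colour are comparable, and the colours of a covering pair are adjacent nodes. In type $\mathrm A$ the ideals are Young diagrams, and in type $\mathrm C$ they are shifted diagrams. In both cases the colour classes are the diagonals.

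The hook formula of Peterson and Proctor (see \cite{NO}) states that
\begin{equation}\label{eq:rpp}
\sum_{\pi}q^{|\pi|}=\prod_{\alpha\in\Inv(\lambda)}\frac1{1-q^{\hgt(\alpha^\vee)}} .
\end{equation}
Here $\pi$ runs over the order-preserving maps $P_\lambda\to\Z_{\ge0}$, and $|\pi|$ is the sum of the values. (By standard monomial theory \cite{Se}, both sides are the Hilbert series of a minuscule Schubert cell of the dual group.)

\section{Newton strata of displays}\label{sec:displays}

From now on $G$ is any adjoint reductive group over $\Z_p$, and $\mu$ is any antidominant minuscule cocharacter. Let $\cO=W(k)$, with fraction field $L$, valuation $\val$, Verschiebung $V$ and Teichm\"uller map $[\,\cdot\,]$. Put $\cO_N=\cO/p^N$. The $\cO_N$-points of a smooth $\cO$-scheme form a smooth $k$-variety. The integer $N$ will always be sufficiently large.

\subsection{Displays}
Let $u_\alpha$ be the root homomorphisms, $U$ the unipotent radical of $B$, and $M$ the centralizer of $\mu$. Put
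$$R_1=\{\alpha:\langle\alpha,\mu\rangle=-1\}.$$
These roots are positive. They generate a vector group $U_1$, normal in $U$, on which $M$ acts linearly.

Following \cite{BP}, let $Y=G(\cO_N)$. Let $H\subset G(\cO_{N+1})$ be the connected group of elements whose reduction lies in the parabolic subgroup opposite to $MU_1$. The formula $\sigma_\mu(h)=\sigma(p^\mu hp^{-\mu})$ defines a morphism $H\to G(\cO_N)$, and $H$ acts on $Y$ by
$$h\cdot g=h\,g\,\sigma_\mu(h)^{-1}.$$
This corresponds to $\sigma$-conjugation of $g\,\sigma(p^\mu)$. By the Newton point of $g\in G(\cO)$ we mean that of $g\,\sigma(p^\mu)$.

The torus $T\subset H$ acts by $\tau\cdot g=[\tau]\,g\,\sigma[\tau]^{-1}$. Hence $\CH^*_T(Y)$ is the quotient of $S$ by the elements $f-\sigma^*f$ with $f\in S^W$. The operator $1-\sigma^*$ is invertible in positive degrees, so
\begin{equation}\label{eq:chowY}
\CH^*_T(Y)=C .
\end{equation}
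This computation is due to Brokemper \cite{Bro}.

\begin{lem}\label{lem:smooth}
The tangent space of $Y$ at $g$ is spanned by the image of $\mathrm{Lie}\,H$ and the vectors $u_\alpha([\epsilon])g$ with $\alpha\in R_1$. Here $\epsilon^2=0$.
\end{lem}
\begin{proof}
After right translation the tangent space is $\bigoplus_{l<N}\mathfrak g_l$, where $\mathfrak g_l$ is the copy of $\mathrm{Lie}\,G$ with coefficients in $V^l[\epsilon k]$. Each summand is stable under $\mathrm{Ad}(g)$. The orbit map has differential
$$\eta\longmapsto\eta-\mathrm{Ad}(g)\,d\sigma_\mu(\eta).$$
The map $\sigma_\mu$ is given by $V^{-1}$ on $U_1$, and it factors through Frobenius on the opposite parabolic subgroup. So $d\sigma_\mu$ sends $\mathfrak g_l$ to $\mathfrak g_{l-1}$ for $l\ge1$, and it vanishes on $\mathfrak g_0\cap\mathrm{Lie}\,H$. Modulo the image, every vector is therefore congruent to one in $\mathfrak g_0$, and then to one in $\mathrm{Lie}\,U_1\subset\mathfrak g_0$.
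\end{proof}

\subsection{Slopes on the wonderful compactification}
Let $\overline G$ be the wonderful compactification of $G$ over $\cO$ \cite{Str,Li}. It is smooth and projective, and $G\times G$ acts on it. It contains an affine space $\overline T\supset T$ with coordinates $t_i=\alpha_i(t)^{-1}$, whose origin we denote by $\mathbf 0$. Put $\overline Y=\overline G(\cO_N)$. The action of $T$, and of $M(\cO_N)$, by $\sigma$-conjugation extends to $\overline Y$.

Fix an integer $\kappa>0$ such that all $\kappa\omega_i$ lie in the root lattice. Let $\rho_o$ be the Weyl module over $\Z_p$ of highest weight $\kappa\omega_o$. It extends to a morphism from $\overline G$ to the projective space of endomorphisms, and $\rho_o(\mathbf 0)$ is the projection onto the highest weight line.

For $z\in\overline G(\cO)$, represent $\rho_o(z)$ by a matrix which is integral and nonzero modulo $p$. Define
$$F_z=p^{-\langle\kappa\omega_o,\mu\rangle}\rho_o(z)\,\rho_o(\sigma(p^\mu))\,\sigma,\qquad
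s_o(z)=\lim_{l\to\infty}\frac{\val(F_z^{\,l})}{\kappa l}\in[0,\infty].$$
If $z\in G(\cO)$ has Newton point $\nu$, then $\kappa s_o(z)$ is the least slope of $F_z$, and $s_o(z)=s_o(\nu)$.

\begin{lem}\label{lem:slope}
Let $\nu$ be a Newton point. The inequalities $s_o(g)\ge s_o(\nu)$ define a closed $H$-stable subset $Z_\nu$ of $Y$. They also hold for every $z\in\overline G(\cO)$ whose reduction lies in the closure of $Z_\nu$ in $\overline Y$.
\end{lem}
\begin{proof}
Let $D$ be the rank of $\rho_o$. By Katz's slope estimate \cite[1.4.3]{Ka}, an element $g\in G(\cO)$ satisfies $s_o(g)\ge s$ if and only if
$$\val(F_g^{\,l+D-1})\ge\kappa ls\qquad\text{for all }l\ge1 .$$
For each $l$ this is a closed condition on $\overline G(\cO_{N'})$, with $N'$ large. On $G(\cO)$ the function $s_o$ takes finitely many values, and $\val(F_g^{\,l})\le\kappa l\,s_o(g)$. So a single large $l$ suffices there, which gives the first claim.

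The truncation maps are smooth, so taking preimages commutes with closure. Hence all the inequalities above hold at $z$. Now let $l\to\infty$.
\end{proof}

\subsection{The universal classes}
Let $[Z_\nu]\in C$ be the sum of the classes of the components of $Z_\nu$ which have codimension $d(\nu)$. The rest of the paper proves the following.

\begin{thm}\label{thm:univ}
\begin{enumerate}
\item The class $[Z_\nu]$ is a linear combination of the $\overline\s_\lambda$ with $n_o(\lambda)=n_o(\nu)$ for all $o$.
\item If $G$ is split, then
$$[Z_\nu]=p^e\prod_{\alpha\in\Inv(\lambda_\nu)}\bigl(p^{\hgt(\alpha^\vee)}-1\bigr)\cdot\overline\s_{\lambda_\nu}$$
with $e\ge0$. The exponent is additive over the simple factors. It is zero in types $\mathrm A,\mathrm B,\mathrm C$, and in type $\mathrm D$ for the vector coweight.
\end{enumerate}
\end{thm}

\begin{proof}[Deduction of Theorems \ref{thm:hook} and \ref{thm:weight}]
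The Dieudonn\'e crystal of the universal abelian scheme, with its tensors, defines a $(G,\mu)$-display on $\Sh$ \cite{BP,Pa}. This gives an $H$-torsor $\mathcal B\to\Sh$ and an equivariant morphism $\mathcal B\to Y$ which preserves Newton points. It also fixes our sign convention for $\mu$.

By the description of the complete local rings due to Faltings and Kisin \cite[\S1.5]{Ki}, the universal deformation of $g$ is $\prod_{\alpha\in R_1}u_\alpha([y_\alpha])\,g$. So $\mathcal B\to Y$ is smooth by Lemma \ref{lem:smooth}. Since $\Sh_\nu$ has pure codimension $d(\nu)$, the classes $[Z_\nu]$ and $[\Sh_\nu]$ have the same pull-back to $\CH^*_T(\mathcal B)$. The same holds for $\overline\s_\lambda$ and $\s_\lambda$, by the definition of the latter. Finally, $\mathcal B/T$ is fibred in affine spaces over a flag bundle on $\Sh$, so $\CH^*(\Sh)\to\CH^*_T(\mathcal B)$ is injective.

Exceptional factors do not occur in Hodge type, and triality exchanges the minuscule coweights of $\mathrm D_4$. This gives the last assertion of Theorem \ref{thm:hook}.
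\end{proof}

\section{Localization maps}\label{sec:loc}

Let $Z\subset Y$ be closed, $H$-stable and of pure codimension $d$, and let $\overline Z$ be its closure in $\overline Y$. We attach to $Z$ one equivariant class for each $w\in W$.

\subsection{The classes $\Theta_w$}
Choose representatives $\dot w\in G(\cO)$, and define
$$f_w:\overline T\times G(\cO_N)\longrightarrow\overline Y,\qquad (t,h)\longmapsto h^{-1}\,\dot w\,[t]\,\sigma(h).$$
Let $T\times T$ act on the source by
$$(\tau,\tau')\cdot(t,h)=\bigl(w^{-1}(\tau)\,t\,\sigma(\tau)^{-1},\ [\tau]\,h\,[\tau']^{-1}\bigr),$$
and on the target through $\tau'$. Then $f_w$ is equivariant. The coordinate $t_i$ has weight $\sigma^*\alpha_i-w\alpha_i$. These weights span the rational characters of the first torus.

The equivariant Chow ring of the source is $\CH^*_T(G/B)$. Put $\Theta_w=f_w^*[\overline Z]$. Its value at $v\in W$ is the localization of $[\overline Z]$ at the point $f_w(\mathbf 0,\dot v)$, where $\tau$ acts through $\tau'=v^{-1}(\tau)$. Since $\overline Z$ is stable under $M(\cO_N)$, this value depends only on $v\mu$. So we may write
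\begin{equation}\label{eq:expand}
\Theta_w=\sum_{\lambda\in W\mu}a_w(\lambda)\,\s_\lambda,\qquad a_w(\lambda)\in S,\quad\deg a_w(\lambda)=d-|\lambda| .
\end{equation}

\begin{lem}\label{lem:restrict}
For every $w$ we have $[Z]=\sum_{|\lambda|=d}a_w(\lambda)\,\overline\s_\lambda$ in $C$.
\end{lem}
\begin{proof}
Restricting from $\overline T$ to $T$ kills the weights of the $t_i$, hence all characters of the first torus. The resulting ring is $C$. The restriction of $f_w$ maps to $Y$, and under (\ref{eq:chowY}) it induces the identity of $C$.
\end{proof}

\subsection{Vanishing}
We first use $w=1$.

\begin{prop}\label{prop:vanish}
If $Z\subset Z_\nu$, then $[Z]$ is a linear combination of the $\overline\s_\lambda$ with $n_o(\lambda)\ge n_o(\nu)$ for all $o$.
\end{prop}
\begin{proof}
Let $\lambda=v\mu$ and $z=\dot v^{-1}\,\mathbf 0\,\sigma(\dot v)$. The operator $F_z$ is conjugate to
$$p^{-\langle\kappa\omega_o,\mu\rangle}\rho_o(\mathbf 0)\,\rho_o(\sigma(p^\lambda))\,\sigma,$$
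so $s_o(z)=\langle\omega_o,\lambda-\mu\rangle=n_o(\lambda)$. This is an integer. By Lemma \ref{lem:slope}, $\Theta_1(\lambda)=0$ unless $n_o(\lambda)\ge n_o(\nu)$ for all $o$.

The weights satisfying these inequalities form an upper set for the Bruhat order. By Proposition \ref{prop:schubert}(1), only they occur in (\ref{eq:expand}). Now apply Lemma \ref{lem:restrict}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}(1)}
If $d=d(\nu)$, a weight which occurs in $[Z]$ has $\sum_o n_o(\lambda)=\sum_o n_o(\nu)$. So all the inequalities in Proposition \ref{prop:vanish} are equalities. \qed

\section{Coxeter elements and the left action}\label{sec:coxeter}

Assume from now on that $G$ is split. Then $Y$ and $Z_\nu$ are products over the simple factors. Components of codimension less than $d(\nu)$ have class zero by Proposition \ref{prop:vanish}, so $[Z_\nu]$ is also a product. We may therefore assume that $G$ is simple and $\mu\ne0$.

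For $\mathrm{PGL}_2$ the only proper stratum is defined by the vanishing of the upper left matrix entry modulo $p$. Its class is $(1-p)\omega_1$, as the theorem asserts. So we assume $r\ge2$.

Let $Z$ be the union of the components of $Z_\nu$ of codimension $d=d(\nu)$, and write $n_i=n_i(\nu)$. Choose representatives $\dot s_i\in G(\Z_p)$ satisfying the braid relations, and take $\dot w$ to be the product along a reduced word. With the numbering of \S\ref{ssec:heap}, put
$$c_i=s_is_{i+1}\cdots s_rs_1\cdots s_{i-1},\qquad c_{r+1}=c_1 .$$
For a Coxeter element $c$, put $\beta_j=\beta_j(c)=\omega_j-c\omega_j$. These are the $r$ positive roots which $c^{-1}$ makes negative. They are linearly independent, and $\langle\omega_j,\beta_j^\vee\rangle=1$.

\subsection{Divisibility}
At a Coxeter element every coefficient in (\ref{eq:expand}) is a monomial.

\begin{lem}\label{lem:monomial}
Let $c$ be a Coxeter element. There are rational numbers $A_c(\lambda)$, vanishing unless $\lambda\le\lambda_\nu$, such that
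$$a_c(\lambda)=A_c(\lambda)\prod_j\beta_j^{\,n_j-n_j(\lambda)} .$$
\end{lem}
\begin{proof}
The degree of $a_c(\lambda)$ is $\sum_j(n_j-n_j(\lambda))$. So it suffices to fix $j$, put $\beta=\beta_j$ and $m=n_j-n_j(\lambda)$, and show that $\beta^m$ divides $a_c(\lambda)$ when $m>0$.

Let $\lambda=v\mu$, and consider the family
$$z(x,y)=\dot v^{-1}\,u_\beta(x)\,\dot c\;\mathbf 0\;u_\beta(y)\,\dot v,\qquad x,y\in\cO_N .$$
It is equivariant if the Witt coordinates $x_l$ and $y_l$ have weights $p^l\beta$ and $p^{l+1}\beta$. Moreover $z(0,0)=f_c(\mathbf 0,\dot v)$.

Lift $x$ and $y$ to $\cO$. On $\rho_j$ the operator $F_z$ has rank one. Its slope is the valuation of the highest-weight matrix coefficient of
$$p^{-\langle\kappa\omega_j,\mu\rangle}\,u_\beta(y)\,p^\lambda\,u_\beta(\sigma x)\,\dot c .$$
Since $c\omega_j=s_\beta\omega_j$, this coefficient is computed in the rank one subgroup of $\beta$. We obtain
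$$s_j(z(x,y))=n_j(\lambda)+\val\bigl(\sigma x+p^{-\langle\beta,\lambda\rangle}y\bigr).$$
Put $y=0$. By Lemma \ref{lem:slope} the family meets $\overline Z$ only where $\val(x)\ge m$. By \S\ref{ssec:chow}, $\beta^m$ divides $\Theta_c(\lambda)$. If $\beta\in\Inv(\lambda)$, put $x=0$ instead. Then $\val(y)\ge m+1$ on $\overline Z$, so $\beta^{m+1}$ divides $\Theta_c(\lambda)$.

We now use induction on $|\lambda|$ and the identity
$$a_c(\lambda)\prod_{\alpha\in\Inv(\lambda)}\alpha=\Theta_c(\lambda)-\sum_{\lambda'<\lambda}a_c(\lambda')\,\s_{\lambda'}(\lambda).$$
The right side is divisible by $\beta^m$. This finishes the proof if $\beta\notin\Inv(\lambda)$.

If $\beta\in\Inv(\lambda)$, we must show that each term of the sum is divisible by $\beta^{m+1}$. When $n_j(\lambda')<n_j(\lambda)$, this holds by induction. When $n_j(\lambda')=n_j(\lambda)$, we have $\lambda'\not\le s_\beta\lambda$, because $n_j(s_\beta\lambda)=n_j(\lambda)-1$. Then $\beta$ divides $\s_{\lambda'}(\lambda)$ by Proposition \ref{prop:schubert}(1) and (2), which supplies the missing factor.
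\end{proof}

\subsection{A recursion}
On functions $A:W\mu\to\Q$ define operators
$$(E_iA)(\lambda)=A(\lambda+\alpha_i^\vee),\qquad (D_iA)(\lambda)=p^{\,n_i-n_i(\lambda)}A(\lambda).$$
A value outside $W\mu$ is read as zero.

\begin{prop}\label{prop:transition}
We have $A_{c_i}=(1-E_i)\,D_i\,A_{c_{i+1}}$.
\end{prop}
\begin{proof}
Write $c=c_i$ and $c'=c_{i+1}=s_ics_i$. Let $z_i\in\overline T$ be the point with $t_i=1$ and all other coordinates zero. It is the limit of a cocharacter orthogonal to $\alpha_i$, so it commutes with $\dot s_i$. Therefore
$$f_c(z_i,\dot v)=f_{c'}(z_i,\dot s_i^{-1}\dot v).$$
For the action which defines $\Theta_c$, the stabilizer of $z_i$ is the kernel of $\theta=p\alpha_i-c\alpha_i$. We localize $[\overline Z]$ at the point above, for the identity component of this kernel, and compute the result in both ways. This gives
\begin{equation}\label{eq:wall}
\Theta_c(\lambda)\equiv(s_i^L\Theta_{c'})(\lambda)\pmod\theta\qquad\text{for all }\lambda .
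\end{equation}

The roots $\alpha_i$ and $c\alpha_i$ have equal length. They are not proportional, because each $c$-orbit of roots has as many elements as the Coxeter number, which is at least $3$. As the type is not $\mathrm G_2$, every root in their plane is proportional to one of them, to their sum, or to their difference. So $\theta$ is not proportional to a root. By Proposition \ref{prop:schubert}(1), the congruence (\ref{eq:wall}) then holds for each Schubert coefficient.

We have $s_i\beta_j(c')=(1-c)s_i\omega_j$. For $j\ne i$ this equals $\beta_j(c)$. For $j=i$ it equals $c\alpha_i$, which is congruent to $p\alpha_i=p\beta_i(c)$. Now take the coefficient of $\s_\lambda$, using Lemma \ref{lem:monomial} and Proposition \ref{prop:schubert}(3), and cancel the common monomial. The result is
$$A_c(\lambda)=p^{\,n_i-n_i(\lambda)}A_{c'}(\lambda)-p^{\,n_i-n_i(\lambda)-1}A_{c'}(\lambda+\alpha_i^\vee).\qedhere$$
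\end{proof}

\subsection{Solution of the recursion}
From now on $c=c_1$ and $A=A_c$. Since $D_i$ commutes with $E_j$ for $j\ne i$, applying Proposition \ref{prop:transition} $r$ times gives
\begin{equation}\label{eq:eigen}
A=(1-E_1)\cdots(1-E_r)\,D\,A,\qquad (DA)(\lambda)=p^{\,d-|\lambda|}A(\lambda).
\end{equation}

Let $P=P_{\lambda_\nu}$. For $\square\in P$, take a saturated chain from the least element to $\square$, and let $\pi_0(\square)$ be the number of steps at which the colour decreases. The colours along the chain form a walk on a tree, starting at the node $1$. So $2\pi_0(\square)$ is the length of the chain minus the distance from $1$ to the colour of $\square$. In particular it does not depend on the chain.

\begin{prop}\label{prop:solve}
We have
$$A(\lambda_\nu)=p^{-|\pi_0|}\,A(\mu)\prod_{\alpha\in\Inv(\lambda_\nu)}\bigl(p^{\hgt(\alpha^\vee)}-1\bigr).$$
\end{prop}
\begin{proof}
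For $\lambda<\lambda_\nu$, equation (\ref{eq:eigen}) expresses $(1-p^{\,d-|\lambda|})A(\lambda)$ through the values at larger weights. So $A(\mu)$ is $A(\lambda_\nu)$ times a rational function of $p$. To find this function, replace $p$ by an indeterminate $q$, put $A(\lambda_\nu)=1$, and iterate (\ref{eq:eigen}) in $\Q[[q]]$.

Each term of the resulting expansion of $A(\mu)$ builds up $P$ in rounds $0,1,2,\dots$. Within a round, elements are added in increasing order of colour. An element added in round $l$ contributes the factor $-q^l$. Terms which have not reached $P$ after $l$ rounds are divisible by $q^l$, and disappear in the limit.

Let $\pi(\square)$ be the round of $\square$. The maps $\pi$ which occur are those that increase weakly along all covers, and strictly along covers where the colour decreases. Equivalently, $\pi-\pi_0$ is nonnegative and order-preserving. By (\ref{eq:rpp}),
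$$A(\mu)=(-1)^d\,q^{|\pi_0|}\prod_{\alpha\in\Inv(\lambda_\nu)}\bigl(1-q^{\hgt(\alpha^\vee)}\bigr)^{-1}.\qedhere$$
\end{proof}

{\bf Example.} Take the basic stratum in signature $(1,2)$, so that $P$ is a chain with two elements. Let $\lambda$ be the weight between $\mu$ and $\lambda_\nu$. Equation (\ref{eq:eigen}) reads
$$A(\lambda)=pA(\lambda)-A(\lambda_\nu),\qquad A(\mu)=p^2A(\mu)-pA(\lambda)+A(\lambda_\nu).$$
Hence $A(\lambda_\nu)=(p-1)(p^2-1)A(\mu)$.

\section{Normalization}\label{sec:normal}

It remains to compute $A(\mu)$. The support of $\beta_j$ is the path from $1$ to $j$. So $\beta_j\in R_1$, and $\beta_i<\beta_j$ only if $i$ is an ancestor of $j$. For $x=(x_1,\dots,x_r)$ put
$$\St(x)=u_{\beta_1}(x_1)\cdots u_{\beta_r}(x_r)\,\dot c=u_{\alpha_1}(\pm x_1)\dot s_1\cdots u_{\alpha_r}(\pm x_r)\dot s_r .$$
This is Steinberg's cross-section \cite{St}. By the second expression, the highest-weight matrix coefficient of $\rho_j(\St(x))$ is $x_j^\kappa$, up to a unit. Define the coordinate subspace
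$$X=\{x\in\cO_N^r:\val(x_j)\ge n_j\text{ for all }j\}.$$

\subsection{Newton points on the cross-section}
The next lemma generalizes the Newton polygon of a companion matrix. Closely related statements appear in \cite{Oo,Ko,HNY}. We include a proof of the form we need.

Let $\xi$ be an antidominant cocharacter, $t\in T(\cO)$ and $x\in\cO^r$. Call $b\in\Q_{\ge0}^r$ {\em admissible} if $b_j\le\val(x_j)$ for all $j$ and $\xi_b=\xi+\sum_jb_j\alpha_j^\vee$ is antidominant.

\begin{lem}\label{lem:newton}
There is a greatest admissible $b$, and $\xi_b$ is the Newton point of $\gamma=\St(x)\,t\,p^\xi$.
\end{lem}
\begin{proof}
Let $\nu'$ be the Newton point and let $b$ be admissible. Choose a rational cocharacter $\eta$ with $\langle\beta_j,\eta\rangle=-b_j$. Then $c^{-1}\eta-\eta=\sum_jb_j\alpha_j^\vee$. After adjoining a root of $p$ fixed by $\sigma$, we have
$$p^\eta\gamma\,p^{-\eta}=\St(x')\,t\,p^{\xi_b},\qquad x'_j=p^{-b_j}x_j .$$
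The $x'_j$ are integral. The least slope on $\rho_j$ therefore gives $\langle\omega_j,\nu'\rangle\ge\langle\omega_j,\xi_b\rangle$.

The admissible vectors are the rational points of a nonempty rational polytope. Choose one with $\sum b_j$ maximal, and let $J=\{j:\langle\alpha_j,\xi_b\rangle=0\}$. If $j\notin J$, then $x'_j$ is a unit, for otherwise $b_j$ could be increased. Also $p^{-\langle\kappa\omega_j,\xi_b\rangle}\rho_j(p^{\xi_b})$ reduces to the projection onto the highest weight line. So equality holds above for $j\notin J$.

Thus $\delta=\nu'-\xi_b$ is a nonnegative combination of the $\alpha_j^\vee$ with $j\in J$, and $\langle\alpha_j,\delta\rangle\le0$ for these $j$. Then $(\delta,\delta)\le0$ for an invariant inner product, so $\delta=0$. The first paragraph now shows that this $b$ is the greatest admissible vector.
\end{proof}

\subsection{The intersection multiplicity}
By Lemma \ref{lem:newton} with $\xi=\mu$, the element $\St(x)[t]$ lies in $Z_\nu$ if and only if $x\in X$.

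\begin{lem}\label{lem:mult}
The pull-back of the cycle $Z$ along the map $T\times\cO_N^r\to Y$, $(t,x)\mapsto\St(x)[t]$, is $m\,[T\times X]$, where $m$ is a power of $p$. If all $n_j\le1$, or if $G$ has type $\mathrm A$ or $\mathrm C$, then $m=1$.
\end{lem}
\begin{proof}
{\em Step 1: a larger family.} Map $Y'=T\times\cO_N^r\times U(\cO_N)$ to $Y$ by $(t,x,u)\mapsto\St(x)[t]u$. By the Bruhat decomposition, left multiplication by $U(\cO_N)$ lifts to $Y'$. So $H\times Y'\to Y$ is smooth by Lemma \ref{lem:smooth}. Let $Z'$ be the reduced preimage of $Z_\nu$ in $Y'$. We will show that $Z'$ is irreducible of codimension $d$. It is then the pull-back of the cycle $Z$.

{\em Step 2: removing $u$.} Lift all data to $\cO$. Put $\gamma(x)=\St(x)[t]p^\mu$ and $u'=p^{-\mu}up^\mu$, so that $\St(x)[t]u\,p^\mu=\gamma(x)u'$. This element is $\sigma$-conjugate to $\sigma^{-1}(u')\gamma(x)$, which we write as
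$$\sigma^{-1}(u')\,\gamma(x)=\St(x^{(1)})\,[t]\,u^{(1)}p^\mu,\qquad x^{(1)}\in\cO^r,\ u^{(1)}\in U(\cO).$$
Repeating the operation gives $x^{(l)}$ and $u^{(l)}$ for all $l$. We claim that $u^{(\mathsf h)}=1$, where $\mathsf h$ is the Coxeter number. The argument is that of He and Lusztig \cite{HL}.

An element of $U(L)$ can be pushed from left to right through a product of factors $u_{\alpha_i}(z)\dot s_i$. This changes the parameters $z$ and leaves a remainder in $U(L)$. Torus factors in between only conjugate the remainder. For a reduced word the remainder is determined by the Bruhat decomposition, so it is unchanged by braid moves. For a reduced word of the longest element $w_0$ it is trivial. Since $c^{\mathsf h}=w_0^2$ in the positive braid monoid \cite{BS}, the remainder for the word $c^{\mathsf h}$ is trivial.

Now push $u'$ through $\sigma(\gamma(x))\,\sigma^2(\gamma(x^{(1)}))\cdots$. The remainder after $l$ factors is $\sigma^l(p^{-\mu}u^{(l)}p^\mu)$. This proves the claim. Put $x^\sharp=x^{(\mathsf h)}$. Then $Z'$ is defined by the condition $x^\sharp\in X$, and $x^\sharp=x$ when $u=1$.

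{\em Step 3: the equations.} The $U_1$-component of $u'$ is trivial modulo $p$, and $U\cap M$ acts on $U_1$ linearly, raising roots. So each operation in Step 2, and hence their composite, has the form
\begin{equation}\label{eq:triang}
x_j^\sharp=x_j+\sum_{i\text{ ancestor of }j}\phi_{ij}\,x_i+p\,\psi_j .
\end{equation}
The functions $\phi_{ij}$ and $\psi_j$ are built from $(t,x,u)$ by ring operations and $\sigma^{-1}$. In particular their classes modulo $p^l$ depend only on the data modulo $p^l$.

If $n_j\ge1$, then $n_i\ge1$ for all ancestors $i$ of $j$, by \S\ref{ssec:heap}. So the equations on the zeroth Witt coordinates say that $x_{j,0}=0$ whenever $n_j\ge1$. Assume this, and let $0<l<n_j$. By (\ref{eq:triang}), the difference $x^\sharp_{j,l}-x_{j,l}$ depends only on coordinates of level less than $l$ and on the $x_{i,l}$ for ancestors $i$.

The $d$ equations $x^\sharp_{j,l}=0$, $l<n_j$, can therefore be solved successively for the $x_{j,l}$. The solutions are $p$-power roots of regular functions of the remaining coordinates. Hence $Z'$ is irreducible of codimension $d$.

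For large $a$ the functions $(x^\sharp_{j,l})^{p^a}$ are regular. They cut out a cycle $m'[Z']$, and on $u=1$ they restrict to $x_{j,l}^{p^a}$. So $m'm=p^{ad}$, and $m$ is a power of $p$. If all $n_j\le1$, then $Z'$ is defined by the vanishing of some of the $x_{j,0}$, and $m=1$.

{\em Step 4: types $\mathrm A$ and $\mathrm C$.} It suffices to show that $H\times T\times\cO_N^r\to Y$ is smooth at $(1,1,0)$. For $\alpha\in R_1$ and $l\ge1$, the tangent vectors
$$u_\alpha(V^l[\epsilon])\,\dot c\qquad\text{and}\qquad u_{c\alpha}(\pm V^{l-1}[\epsilon])\,\dot c$$
are congruent modulo the image of $\mathrm{Lie}\,H$. By Lemma \ref{lem:smooth}, it is enough to show that every root of $R_1$ lies on a string $\beta_j,c\beta_j,\dots,c^l\beta_j$ contained in $R_1$.

Start from a root of $R_1$ and apply $c^{-1}$ repeatedly. We eventually leave $R_1$, since each $c$-orbit sums to zero. Let $\alpha$ be the last root before leaving. The coefficient of $\alpha_1$ in $c^{-1}\alpha$ is $1-\langle\alpha,\alpha_1^\vee\rangle$, so $\langle\alpha,\alpha_1^\vee\rangle>0$.

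In types $\mathrm A_r$ and $\mathrm C_r$ exactly $r$ roots of $R_1$ have this property. They correspond to the matrix entries in the row or column of $\alpha_1$. The $r$ roots $\beta_j$ have it, because $c^{-1}\beta_j<0$. So $\alpha$ is one of the $\beta_j$.
\end{proof}

\begin{prop}\label{prop:initial}
We have $A(\mu)=m\prod_j p^{\binom{n_j}2}$.
\end{prop}
\begin{proof}
Extend the map of Lemma \ref{lem:mult} to
$$\iota:\overline T\times\cO_N^r\longrightarrow\overline Y,\qquad(t,x)\longmapsto\St(x)[t].$$
The source is a representation of $T$, in which $t_i$ has weight $p\alpha_i-c\alpha_i$ and $x_{j,l}$ has weight $p^l\beta_j$. The map is equivariant and sends the origin to $f_c(\mathbf 0,1)$. So $\iota^*[\overline Z]=\Theta_c(\mu)=a_c(\mu)$.

Suppose that $\iota(t,x)\in\overline Z$. Lift $x$ to $\cO^r$, and lift $[t]$ to a point $\tilde t\in\overline T(\cO)$ with nonzero coordinates. Then $\tilde t\,p^\mu\in T(\cO)p^\xi$ for an antidominant $\xi$. By Lemma \ref{lem:newton} we have $s_j(\St(x)\tilde t\,)\le\val(x_j)$. By Lemma \ref{lem:slope} it follows that $x\in X$.

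Thus $\iota^*[\overline Z]$ is supported on $\overline T\times X$. It equals $m[\overline T\times X]$ by Lemma \ref{lem:mult}. The class of this subspace is $\prod_j\prod_{l<n_j}p^l\beta_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}(2)}
By Lemmas \ref{lem:restrict} and \ref{lem:monomial}, we have $[Z_\nu]=A(\lambda_\nu)\,\overline\s_{\lambda_\nu}$. Propositions \ref{prop:solve} and \ref{prop:initial} give the stated formula, with
$$p^e=m\cdot p^{\sum_j\binom{n_j}2-|\pi_0|}.$$
The class $\Theta_c$ is integral, so $A(\lambda_\nu)$ is an integer. The hook product is prime to $p$, and hence $e\ge0$.

In types $\mathrm A$ and $\mathrm C$ we have $m=1$, and $\pi_0$ takes the values $0,1,\dots,n_j-1$ on the diagonal of colour $j$. So $e=0$.

In type $\mathrm B$, and in type $\mathrm D$ with the vector coweight, we have $s_j(\nu)\le-\langle\omega_j,\mu\rangle\le1$. So all $n_j\le1$ and $m=1$. No colour is repeated in $P$, so $\pi_0=0$, and again $e=0$. \qed

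\section{Hook lengths for basic strata}\label{sec:table}

For the basic stratum of a split group we have $\nu=0$ and $n_j=\lceil-\langle\omega_j,\mu\rangle\rceil$. The exponent $e$ is zero in the first six rows. It is not determined here in the last three.

$$\begin{array}{|l|c|l|}
\hline
(G,\mu)&\text{codimension}&\text{hook lengths}\\
\hline
\text{signature }(1,n-1)&n-1&1,2,\dots,n-1\\
\text{signature }(2,2)&3&1,1,3\\
\text{signature }(2,3)&5&1,1,2,3,4\\
\text{signature }(3,4)&9&1,1,1,2,3,3,4,5,6\\
\mathrm B_r&r&1,2,\dots,r\\
\mathrm D_r,\text{ vector}&r&1,1,3,4,\dots,r\\
\hline
\mathrm D_5,\text{ half-spin}&7&1,1,2,3,4,5,6\\
\mathrm E_6&10&1,1,2,2,4,5,5,6,8,9\\
\mathrm E_7&15&1,1,1,3,3,4,5,5,6,7,8,9,10,12,14\\
\hline
\end{array}$$

\begin{thebibliography}{EvdG}
\bibitem[BP]{BP} O. B\"ultel and G. Pappas, {\em $(G,\mu)$-displays and Rapoport--Zink spaces}, J. Inst. Math. Jussieu 19 (2020).
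\bibitem[Bri]{Bri} M. Brion, {\em Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).
\bibitem[Bro]{Bro} D. Brokemper, {\em On the Chow ring of the stack of truncated Barsotti--Tate groups}, Pacific J. Math. 296 (2018).
\bibitem[BS]{BS} E. Brieskorn and K. Saito, {\em Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
\bibitem[EG]{EG} D. Edidin and W. Graham, {\em Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem[EvdG]{EvdG} T. Ekedahl and G. van der Geer, {\em Cycle classes of the E-O stratification on the moduli of abelian varieties}, in Algebra, Arithmetic, and Geometry I, Progr. Math. 269 (2009).
\bibitem[vdG]{vdG} G. van der Geer, {\em Cycles on the moduli space of abelian varieties}, in Moduli of Curves and Abelian Varieties, Vieweg, 1999.
\bibitem[GH]{GH} G. van der Geer and S. Harashita, {\em The cycle class of the supersingular locus of principally polarized abelian varieties}, arXiv:2307.14393.
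\bibitem[Ha]{Ha} P. Hamacher, {\em The almost product structure of Newton strata in the deformation space of a Barsotti--Tate group with crystalline Tate tensors}, Math. Z. 287 (2017).
\bibitem[HL]{HL} X. He and G. Lusztig, {\em A generalization of Steinberg's cross section}, J. Amer. Math. Soc. 25 (2012).
\bibitem[HNY]{HNY} X. He, S. Nie and Q. Yu, {\em Affine Deligne--Lusztig varieties with finite Coxeter parts}, Algebra Number Theory 18 (2024).
\bibitem[HV]{HV} P. Hamacher and E. Viehmann, {\em Irreducible components of minuscule affine Deligne--Lusztig varieties}, Algebra Number Theory 12 (2018).
\bibitem[IMN]{IMN} T. Ikeda, L. C. Mihalcea and H. Naruse, {\em Double Schubert polynomials for the classical groups}, Adv. Math. 226 (2011).
\bibitem[Ka]{Ka} N. Katz, {\em Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Ki]{Ki} M. Kisin, {\em Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
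\bibitem[Kn]{Kn} A. Knutson, {\em A Schubert calculus recurrence from the noncomplex $W$-action on $G/B$}, preprint, 2003.
\bibitem[Ko]{Ko} R. Kottwitz, {\em Dimensions of Newton strata in the adjoint quotient of reductive groups}, Pure Appl. Math. Q. 2 (2006).
\bibitem[Li]{Li} S. Li, {\em An equivariant compactification for adjoint reductive group schemes}, preprint, 2023.
\bibitem[NO]{NO} H. Naruse and S. Okada, {\em Skew hook formula for $d$-complete posets via equivariant $K$-theory}, Algebr. Comb. 2 (2019).
\bibitem[Oo]{Oo} F. Oort, {\em Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000).
\bibitem[Pa]{Pa} G. Pappas, {\em On integral models of Shimura varieties}, Math. Ann. 386 (2023).
\bibitem[Pr]{Pr} R. Proctor, {\em Bruhat lattices, plane partition generating functions, and minuscule representations}, European J. Combin. 5 (1984).
\bibitem[Ri]{Ri} R. Rim\'anyi, {\em Thom polynomials, symmetries and incidences of singularities}, Invent. Math. 143 (2001).
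\bibitem[Se]{Se} C. S. Seshadri, {\em Geometry of $G/P$, I}, in C. P. Ramanujam: A Tribute, Springer, 1978.
\bibitem[St]{St} R. Steinberg, {\em Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[Ste]{Ste} J. Stembridge, {\em Minuscule elements of Weyl groups}, J. Algebra 235 (2001).
\bibitem[Str]{Str} E. Strickland, {\em A vanishing theorem for group compactifications}, Math. Ann. 277 (1987).
\bibitem[WZ]{WZ} T. Wedhorn and P. Ziegler, {\em Tautological rings of Shimura varieties and cycle classes of Ekedahl--Oort strata}, arXiv:1811.04843.
\bibitem[XZ]{XZ} L. Xiao and X. Zhu, {\em Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}

\end{document}
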